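# A nonlinear fast dynamo for the fractional Magneto-Hydrodynamic equations with stochastic forcing in the velocity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional MHD equations with hyperviscosity and ordinary resistivity $\eta$. Only the velocity is forced, by a time-periodic shear force and a white-in-time noise with a power-law spectrum. We prove that the full nonlinear system amplifies and sustains every non-zero seed field. The expected time average of the magnetic energy exceeds a constant independent of $\eta$, from a time that is also independent of $\eta$. Almost surely, all limits of the empirical measures are invariant measures with non-zero magnetic field. The key step is a growth estimate for the induction equation that survives arbitrary adapted perturbations of the velocity.

## 1. Introduction

A conducting fluid stretches the magnetic field it carries, and the field pushes back through the Lorentz force. With fractional dissipation, this interaction is governed by the Magneto-Hydrodynamic (MHD) equations
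$$
\partial_tu+u\cdot\nabla u+\nu(-\Delta)^\alpha u=-\nabla p+b\cdot\nabla b,\qquad
\partial_tb+u\cdot\nabla b+\eta(-\Delta)^\beta b=b\cdot\nabla u .
$$
Wu [21] established global regularity in dimension $d$ for $\alpha,\beta\ge\frac12+\frac d4$.

For the randomly forced equations in two dimensions, Barbu and Da Prato [3] proved unique ergodicity when both fields are forced. Peng, Huang and Zheng [17] proved exponential mixing for $\alpha,\beta>1$ with noise in only four magnetic modes, using the theory of Hairer and Mattingly [12]. In both works the noise feeds the magnetic field directly.

In planets and stars only the fluid is driven, and the field has to be maintained by dynamo action. This is impossible in two dimensions [22]. In three dimensions the state $b=0$ is invariant. One then wants to know whether there is a second, magnetised statistical equilibrium, whether every seed reaches such a state, and whether its magnetic energy survives as $\eta\to0$.

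We address these questions for the following system on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$:
$$
\begin{cases}
du+\big[u\cdot\nabla u+\nu(-\Delta)^\alpha u\big]dt=\big[-\nabla p+b\cdot\nabla b+f\big]dt+\nu(-\Delta)^{\theta/2}Q\,dW,\\
\partial_tb+u\cdot\nabla b-\eta\Delta b=b\cdot\nabla u,\\
\nabla\cdot u=\nabla\cdot b=0,\qquad u(0)=u_0,\quad b(0)=b_0 .
\end{cases}\tag{1.1}
$$
Here $W$ is a cylindrical Wiener process on the space $H$ of square-integrable, divergence-free, mean-zero fields. The force
$$f(t,x)=\big(a'(t)+\nu a(t)\big)\sin x_2\,e_1$$
is of Kolmogorov type, with $a$ smooth and 1-periodic.

**Hypothesis 1.1.** $\theta>\frac72$, $\alpha>\theta+4$, and $Q$ is a bounded invertible operator on $H$.

**Theorem 1.1.** *Under Hypothesis 1.1 there are an amplitude $a$ and constants $c,\nu_0>0$ with the following property. For every $\nu\ge\nu_0$ and every $(u_0,b_0)\in H\times H$ with $b_0\ne0$, there is $T_0$ such that*
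$$
\inf_{0<\eta\le1}\ \inf_{T\ge T_0}\ \frac1T\int_0^T\mathbb E\|b(t)\|_{L^2}^2\,dt\ \ge\ c\nu .
$$
*For each $\eta\in(0,1]$, the system has an invariant measure carried by $\{b=0\}$ and another carried by $\{b\neq0\}$.*

The kinetic energy of the field-free flow is of order $\nu$. The field therefore reaches a fixed fraction of equipartition, however small the resistivity. The complete statement, including almost sure results, is Theorem 2.1.

Most rigorous dynamo theory is kinematic, meaning that the Lorentz force is dropped. Coti Zelati, Sorella and Villringer [8] recently constructed smooth steady flows on $\mathbb T^3$ whose growth rate is bounded below uniformly in $\eta$. Rowan [18] constructed a smooth random one. For the full equations, Navarro-Fernández and Villringer [15] proved nonlinear instability of the Taylor–Couette flow. These results concern the departure from $b=0$. The level at which the field then settles has been studied by simulation and scaling arguments [1, 9, 19].

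On the probabilistic side, Coti Zelati and Hairer [7] and Hairer and Stacy [14] obtained a second invariant measure from a transverse instability in finite-dimensional fluid models. We know of no earlier lower bound on the magnetic energy that is uniform in $\eta$ and holds for all non-zero seeds.

A positive kinematic growth rate does not give such a bound. Once the field has been strong, it may be left in any configuration, for instance concentrated below the resistive scale. Even a weak Lorentz force is correlated with the field and could cancel its growing part. We therefore need growth from *every* configuration, under *every* small adapted perturbation of the flow. This is Theorem 5.1, and its proof has three ingredients.

1. In a negative Sobolev norm matched to the noise, Ohmic dissipation is comparable to the quadratic variation that the field induces in its own lowest modes. An explicit Lyapunov function turns this into a bound on decay that is uniform in $\eta$.
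2. A chain of Lie brackets shows that two particular cross-stream components of the field are rarely small.
3. A short pulse of shear converts these components into a much larger streamwise field.

The physical mechanism is related to the incoherent $\alpha$–$\Omega$ dynamo of Vishniac and Brandenburg [20]. The idea that noise limits decay by refilling low modes comes from work on passive scalars [6, 13]. Following the expected logarithm of a few modes from period to period is also the strategy of [18], where it rests on an exact algebraic structure of the flow.

Section 2 fixes notation and states the main theorem. Section 3 contains the moment estimates and Section 4 the bracket computations. Section 5 proves the growth estimate, and Section 6 deduces the main theorem.

## 2. Preliminaries

### 2.1. Mathematical setting

Let $H^n$ be the space of real, divergence-free, mean-zero fields with norm $\|u\|_n^2=\sum_{k\neq0}|k|^{2n}|\hat u_k|^2$. We write $H=H^0$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. For a general test field, $\|\cdot\|_n$ is the usual Sobolev norm. We also use $|u|_n=\sum_k|k|^n|\hat u_k|$.

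Let $\Pi$ be the orthogonal projection onto $H$, and set
$$
\Lambda=(-\Delta)^{1/2},\qquad A=\Lambda^{2\alpha},\qquad B(u,u')=\Pi(u\cdot\nabla u'),
$$
$$
[u,u']=u\cdot\nabla u'-u'\cdot\nabla u,\qquad L_ub=[b,u]=\operatorname{curl}(u\times b).
$$
Put $s=2\alpha-\theta$ and fix $\sigma$ with
$$\tfrac52<\sigma<\min\{3,\ \theta-1,\ \alpha-\theta-\tfrac32\}.$$
Then $|u|_1\le C\|u\|_\sigma$. Since $\sigma>\frac52$ and $s+1+\sigma<2\alpha$,
$$
\|B(u,u')\|_{-\sigma}\le C\|u\|\|u'\|,\qquad \int_0^\infty\|e^{-\nu tA}\|_{H^{-\sigma}\to H^{s+1}}\,dt\le \frac C\nu .\tag{2.1}
$$
We always assume $\nu\ge1$ and $0<\eta\le1$. The field is measured in the norm
$$
\|b\|_*^2=\sum_k\frac{|k|^{-2s}}{1+\eta|k|^2}|\hat b_k|^2,\qquad\text{which satisfies}\qquad \tfrac12\|b\|_{-s-1}^2\le\|b\|_*^2\le\|b\|_{-s}^2 .
$$

Fix a non-negative $a_0\in C_c^\infty(0,1)$ with integral one. For $N\ge2$ and $0<\tau\le\frac14$, let $a$ be the 1-periodic function with
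$$a(t)=\frac N\tau\,a_0\Big(\frac{t-1/2}{\tau}\Big),\qquad 0\le t\le 1 .$$
The shear flow $S=a(t)\sin x_2\,e_1$ satisfies $\partial_tS+\nu AS=f$ and vanishes at integer times.

Write $W=\sum_i\beta_iW^i$ in an orthonormal basis $(\beta_i)$ of $H$, and let $\xi_i=\Lambda^{-s}Q\beta_i$. Then $\sum_i\|\xi_i\|_3^2<\infty$. Define
$$
v(t)=\nu\int_0^te^{-\nu(t-t')A}\Lambda^\theta Q\,dW(t'),\qquad z=(\nu A)^{-1}v,\qquad g(t)=-\int_0^te^{-\nu(t-t')A}B(v,v)\,dt' .
$$
The process $z$ satisfies
$$dz=-v\,dt+\sum_i\xi_i\,dW^i .\tag{2.2}$$
We abbreviate $[\![z]\!]=\|z\|_{\sigma+2\alpha}$, and note that $|z|_{s+3}\le C[\![z]\!]$.

Let $U=(u,b)$. Since $f$ is periodic, $U_n=U(n)$ is a time-homogeneous Markov chain on $H\times H$. An *invariant measure* means an invariant probability measure of this chain. It is *magnetised* if it gives no mass to $\{b=0\}$. The empirical measures are $\mu_n=\frac1n\sum_{k<n}\delta_{U_k}$.

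### 2.2. Main theorem

**Theorem 2.1.** *Assume Hypothesis 1.1. There are positive constants $N,\tau,\nu_0,c,C$, depending only on $\alpha,\theta,Q,a_0$, such that the following holds for all $\nu\ge\nu_0$ and $\eta\in(0,1]$.*

*(i) (Amplification) If $b_0\ne0$ and $T\ge C\big(\log\nu+\|U_0\|^2+\log^+(1/\|b_0\|_{-s-1})\big)$, then*
$$\frac1T\int_0^T\mathbb E\|b(t)\|^2dt\ge c\nu .$$

*(ii) (Persistence) If $b_0\neq0$, then almost surely $(\mu_n)$ is tight, all its limit points are magnetised invariant measures, and*
$$\liminf_{T\to\infty}\frac1T\int_0^T\|b(t)\|^2dt\ge c\nu .$$

*(iii) (Invariant measures) There is an ergodic invariant measure carried by $\{b=0\}$, and there is a magnetised one. Every invariant measure has finite moments of all orders. Every magnetised invariant measure $\mu$ satisfies*
$$\mathbb E_\mu\int_0^1\|b\|^2dt\ \ge\ c\max\Big\{\nu,\ \mathbb E_\mu\int_0^1\|u\|^2dt\Big\}.$$

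*(iv) (Kinematic growth) Let $u$ solve (1.1) with $b_0=0$, and let $\partial_tb'=L_ub'+\eta\Delta b'$ with $b'(0)\in H\setminus\{0\}$. Then almost surely $\liminf_{t\to\infty}t^{-1}\log\|b'(t)\|\ge2$.*

**Remark 2.1.** The fields $\nu^{-1}U(t/\nu)$ solve the same equations with viscosity $1$, resistivity $\eta/\nu$, noise amplitude $\nu^{-1/2}$ and a force of period $\nu$. The theorem thus describes a weakly stirred viscous fluid at arbitrarily large magnetic Reynolds number. The shear flow $S$ alone is planar, so it is not a dynamo.

**Remark 2.2.** The noise is rough in space, although $u$ is $C^1$ in space. The condition $\theta>\frac72$ lets the noise dominate, at every scale, the Lorentz force of a field with small energy. The condition on $\alpha$ then keeps the velocity regular. We do not treat $\alpha=1$ or finitely many forced modes. We also do not prove uniqueness of the magnetised measure, or an upper bound on its energy that is uniform in $\eta$.

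**Example 2.1.** Hypothesis 1.1 holds for $\alpha=8$, $\theta=\frac{15}4$ and $Q=I$. This noise is homogeneous and has no helicity.

## 3. Moment estimates on $v$, $z$, $g$ and $U$

We use the following Gaussian bound twice. If $\Xi$ is a centred Gaussian vector in a Hilbert space and $4\kappa\mathbb E\|\Xi\|^2\le1$, then
$$\mathbb E e^{\kappa\|\Xi\|^2}\le e^{2\kappa\mathbb E\|\Xi\|^2}.\tag{3.1}$$

**Lemma 3.1.** *There is $\gamma>0$ such that, for all $p\ge1$ and $\nu\ge1$,*
$$
\sup_t\mathbb E\|v(t)\|_\sigma^p\le C_p\nu^{p/2},\qquad
\mathbb E\Big(\sup_{0\le t'<t\le1}\frac{[\![z(t)-z(t')]\!]}{(t-t')^\gamma}\Big)^p\le C_p\nu^{-p/4},\qquad
\sup_t\mathbb E\|g(t)\|_{s+1}^2\le C .
$$

*Proof.* A Fourier coefficient of $v$ is an Ornstein–Uhlenbeck process with variance at most $C\nu|k|^{2\theta-2\alpha}$. Its increments have variance at most $C\nu^2|k|^{2\theta}\min\{t-t',(\nu|k|^{2\alpha})^{-1}\}$. Since $2\sigma+2\theta-2\alpha<-3$, we obtain $\mathbb E\|v\|_\sigma^2\le C\nu$ and, for small $\varepsilon>0$,
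$$\mathbb E[\![z(t)-z(t')]\!]^2\le C\nu^{\varepsilon-1}(t-t')^\varepsilon .$$
Gaussianity and Kolmogorov's criterion give the first two bounds. The third follows from the first and (2.1). ∎

In the rest of this section, constants may depend on $N$ and $\tau$.

**Lemma 3.2.** *For each $U_0\in H\times H$, system (1.1) has a unique solution with $U\in C_t(H\times H)$, $u-v\in L^2_{t,\rm loc}H^\alpha$ and $b\in L^2_{t,\rm loc}H^1$. It depends continuously on $U_0$. Moreover:*

*(1) For each $R$ there is a compact set that contains $U(1)$ whenever $\|U_0\|+\sup_{[0,1]}\|v\|_\sigma\le R$.*

*(2) For each $p\ge1$ there are $q<1$ and $C$, depending on $p,\nu,\eta$, such that*
$$\mathbb E\|U(1)\|^{2p}\le q\|U_0\|^{2p}+C,\qquad\sup_{t\le1}\mathbb E\|U(t)\|^{2p}\le C(1+\|U_0\|^{2p}).$$

*Proof.* Let $y=u-v$ and $\mathcal E=\|y\|^2+\|b\|^2$. The pair $(y,b)$ solves a random PDE. The terms $\langle B(b,b),y\rangle$ and $\langle b\cdot\nabla y,b\rangle$ cancel, and $\langle B(u,u),y\rangle=\langle B(u,v),y\rangle$. Hence
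$$
\frac{d\mathcal E}{dt}+\nu\|y\|_\alpha^2+2\eta\|b\|_1^2\le C\|v\|_\sigma\mathcal E+\frac C\nu\big(\|v\|_\sigma^4+\|f\|^2\big).\tag{3.2}
$$
Galerkin approximation gives existence. Since $H^\alpha\subset W^{1,\infty}$, two solutions satisfy
$$\frac d{dt}\|U-U'\|^2\le C\big(\|u\|_\sigma+\|b\|_1^2+\|b'\|_1^2\big)\|U-U'\|^2 .$$
This gives uniqueness and continuity.

For (1), Duhamel's formula and (2.1) bound $\|u(1)\|_1$. Also $\frac d{dt}\|b\|_1^2\le C\eta^{-1}\|u\|_\sigma^2\|b\|_1^2$, while (3.2) bounds $\int_0^1(\|u\|_\sigma^2+\|b\|_1^2)dt$. This bounds $\|b(1)\|_1$.

For (2) we use Flandoli's device [10]. Let $v^\lambda$ be defined like $v$, with $\nu A+\lambda$ in place of $\nu A$. Then (3.2) holds with $v^\lambda$ in place of $v$ and $f+\lambda v^\lambda$ in place of $f$. The corresponding energy satisfies
$$\frac{d\mathcal E}{dt}\le\Big(-\frac\eta2+\frac C\eta\|v^\lambda\|_\sigma^2\Big)\mathcal E+C_\lambda\big(1+\|v^\lambda\|_\sigma^4\big).$$
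As $\lambda\to\infty$, we have $\mathbb E\int_0^1\|v^\lambda\|_\sigma^2dt\to0$. For large $\lambda$, Gronwall's lemma and (3.1) give $\|\mathcal E(1)\|_{L^p(\Omega)}\le e^{-\eta/4}\mathcal E(0)+C$. They also give $\|\mathcal E(t)\|_{L^p(\Omega)}\le 2\mathcal E(0)+C$ for $t\le1$. This proves (2). ∎

**Lemma 3.3.** *For all large $\nu$ and all $T>0$, with $C$ independent of $\nu$ and $\eta$,*
$$
\mathbb E\|b(T)\|^2+\frac\nu2\,\mathbb E\int_0^T\|u-v\|^2dt\le\|U_0\|^2+C\nu^{1/2}\,\mathbb E\int_0^T\|b\|^2dt+C\nu T .
$$

*Proof.* Let $\mathcal G=\exp(\nu^{-3/2}\|v\|_{\sigma-\alpha}^2)$. By Itô's formula, the drift of $\mathcal G$ is at most
$$\mathcal G\big((-2\nu^{-1/2}+C\nu^{-1})\|v\|_\sigma^2+C\nu^{1/2}\big).$$
Combine this with (3.2), Young's inequality and $\|f\|\le C\nu$. For large $\nu$, the drift of $\mathcal G\mathcal E$ is at most
$$
-\nu\|y\|^2+\mathcal G\mathcal E\big(C\nu^{1/2}-\nu^{-1/2}\|v\|_\sigma^2\big)+C\nu^{-1}\mathcal G\big(\|v\|_\sigma^4+\nu^2\big).
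$$
The middle term is positive only if $\|v\|_\sigma^2\le C\nu$, and then $\mathcal G\le C$. So it is at most $C\nu^{1/2}\mathcal E$. By (3.1) and Lemma 3.1, the last term has expectation at most $C\nu$. We localise, take expectations, and absorb $C\nu^{1/2}\|y\|^2$ into the left side. ∎

## 4. Lie bracket computations

Let $\mathcal T$ be the Lie algebra of trigonometric polynomials in $H$. For a finite-dimensional $\mathcal V\subset\mathcal T$, let $P_{\mathcal V}$ be the orthogonal projection onto $\mathcal V$. Define the seminorm $q_{\mathcal V}$ by
$$q_{\mathcal V}(b)^2=\sum_\varphi\sum_i\langle L_{\xi_i}b,\varphi\rangle^2,$$
where $\varphi$ runs over an orthonormal basis of $\mathcal V$. It measures the noise received by $P_{\mathcal V}b$.

We have $\langle L_\xi b,\varphi\rangle=\langle\xi,b\times\operatorname{curl}\varphi\rangle$. Since $Q$ is invertible,
$$
q_{\mathcal V}(b)^2\asymp\sum_\varphi\|\Pi(b\times\operatorname{curl}\varphi)\|_{-s}^2=\sum_\varphi\big\|[\operatorname{curl}\varphi,b]\big\|_{-s-1}^2 .\tag{4.1}
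$$
Throughout, $\chi$ and $\tilde\chi$ range over $\{\cos,\sin\}$.

### 4.1. Covering the lowest modes

Let $\mathcal V_*=\operatorname{span}\{e_i\chi(x_j):i\ne j\}$. Note that $\operatorname{curl}\mathcal V_*=\mathcal V_*$.

**Lemma 4.1.** *For all $b\in H$, $q_{\mathcal V_*}(b)\asymp\|b\|_{-s}$.*

*Proof.* We have $[e_i\chi(x_j),b]=\chi\,\partial_ib-\chi'b_je_i$. Since $\sum_\chi\chi^2=1$ and $\sum_\chi\chi\chi'=0$,
$$\partial_ib=\sum_\chi\chi(x_j)\,[e_i\chi(x_j),b].$$
Multiplication by a smooth function is bounded on every Sobolev space, so both bounds follow from (4.1). ∎

### 4.2. Covering the cross-stream modes

The shear will amplify the component of $b$ in
$$\mathcal V_0=\operatorname{span}\{\Pi(e_2\cos x_2\,\chi(x_3))\}_\chi,\qquad\text{for which}\qquad\operatorname{curl}\mathcal V_0=\operatorname{span}\{e_1\cos x_2\,\chi(x_3)\}_\chi .$$
Call a finite-dimensional space $\mathcal V'\subset\mathcal T$ a *successor* of $\mathcal V$ if
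$$\operatorname{curl}\mathcal V'\subset\operatorname{curl}\mathcal V+\operatorname{span}[\mathcal T,\operatorname{curl}\mathcal V].$$

**Lemma 4.2.** *(1) If $\mathcal V'$ is a successor of $\mathcal V$, then $\|P_{\mathcal V'}b\|\le C(\|P_{\mathcal V}b\|+q_{\mathcal V}(b))$.*

*(2) A finite chain of successors leads from $\mathcal V_0$ to $\mathcal V_*$.*

*Proof.* (1) If $\operatorname{curl}\varphi'=[\xi,\omega]$, then $\varphi'=\Pi(\omega\times\xi)$. Hence $\langle b,\varphi'\rangle=\langle\xi,b\times\omega\rangle$, and (4.1) applies.

(2) It suffices to show that the ideal $\mathfrak I\subset\mathcal T$ generated by $\operatorname{curl}\mathcal V_0$ contains $\mathcal V_*$. For trigonometric polynomials $p,\tilde p$ in $x_2$, with $\tilde p$ of mean zero,
$$
\begin{aligned}
&\text{(a)}\quad \textstyle\sum_\chi[e_2\chi(x_3),\,e_1p\,\chi(x_3)]=e_1p',\\
&\text{(b)}\quad [e_2\chi(x_3),\,e_1p]=e_1p'\chi(x_3),\\
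&\text{(c)}\quad [e_3\tilde p,\,e_1p\,\chi(x_3)]=e_1\tilde p\,p\,\chi'(x_3).
\end{aligned}
$$
Let $\mathcal A$ be the space of those $p$ for which $e_1p\,\chi(x_3)\in\mathfrak I$ for both $\chi$. It contains $\cos x_2$, and hence $\cos^2x_2$ by (c). By (a) and (b) it is stable under $p\mapsto p''$. So it contains $\cos2x_2$, and therefore $1$. By (c) it contains $\sin x_2$. Using (a) once more, we find that $\mathfrak I$ contains $e_1\chi(x_2)$ and $e_1\chi(x_3)$.

For $\{j,l\}=\{2,3\}$ we then have
$$\sum_{\tilde\chi}\big[e_1\tilde\chi(x_l),\ e_j\sin x_1\,\chi(x_l)\tilde\chi(x_l)\big]=e_j\cos x_1\,\chi(x_l)\in\mathfrak I .$$
This is the starting family with $(1,2,3)$ replaced by $(j,1,l)$. The same argument gives $e_j\chi(x_1),e_j\chi(x_l)\in\mathfrak I$. ∎

## 5. Growth properties of the induction equation

In this section $0\le t\le1$. Let $w$ be any progressively measurable process such that
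$$\Theta:=\int_0^1\|w\|_{s+1}\,dt<\infty\quad\text{a.s.}$$
Let $b$ solve
$$\partial_tb=L_ub+\eta\Delta b,\qquad u=v+y,\qquad y=S+g+w,\tag{5.1}$$
with deterministic $b(0)\in H\setminus\{0\}$.

**Theorem 5.1.** *There are $N,\tau,\nu_1,K_0,C_0$ such that the following holds for all $\nu\ge\nu_1$, $\eta\in(0,1]$, $b(0)$ and $w$. Almost surely $b(t)\neq0$ on $[0,1]$, and*
$$d:=\min\Big\{K_0,\ \log\frac{\|b(1)\|_*}{\|b(0)\|_*}\Big\}\qquad\text{satisfies}\qquad\mathbb Ed\ge3-C_0\,\mathbb E\Theta,\quad \mathbb Ed^2\le C_0(1+\mathbb E\Theta^2).$$

Until $N$ and $\tau$ are fixed at the end of the section, constants $C$ do not depend on $\nu,\eta,N,\tau,b(0)$ or $w$.

### 5.1. Preliminaries

The Fourier coefficient of $L_ub$ at $k$ is
$$\sum_{q+j=k}ik\times(\hat u_q\times\hat b_j)=\sum_{q+j=k}\big(i(q\cdot\hat b_j)\hat u_q-i(j\cdot\hat u_q)\hat b_j\big).$$
In the manner of Bony [5], write $L_u=T_u+R_u$, where $T_u$ retains the terms with $|q|\le\min\{|j|,|k|\}$. In $T_u$ we have $|j|/2\le|k|\le2|j|$. In $R_u$ we have $|j|,|k|\le2|q|$.

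A *weight* is a positive radial Fourier multiplier $m$ with $|\nabla^nm(k)|\le C|k|^{-n}m(k)$ for $n=1,2$. Put $\|b\|_{(m)}^2=\langle mb,b\rangle$ and $\mathcal C_u=mT_u+T_u^*m$.

**Lemma 5.1.** *The following estimates hold:*
$$\|R_ub\|_n\le C|u|_{n+n'+1}\|b\|_{-n'}\quad(n\ge-1,\ n'\ge0),\qquad\|T_ub\|_{n-1}\le C|u|_0\|b\|_n\quad(n\in\mathbb R),\tag{5.2}$$
$$\|R_ub\|_{-3}\le C\|u\|_n\|b\|_{-n}\quad(n\ge0),\qquad\sum_i\|R_{\xi_i}b\|_{-3}^2\le C\|b\|_{-s}^2,\tag{5.3}$$
$$|\langle\mathcal C_ub,b'\rangle|\le C|u|_1\|b\|_{(m)}\|b'\|_{(m)},\qquad|\langle\mathcal C_ub,\Delta b\rangle|\le C|u|_1\|\Lambda b\|_{(m)}^2,\tag{5.4}$$
$$|\langle\mathcal C_\zeta b,T_ub\rangle|\le C|\zeta|_2|u|_1\|b\|_{(m)}^2 .\tag{5.5}$$

*Proof.* Estimate (5.2) is Young's convolution inequality. By Cauchy–Schwarz, the map $u\mapsto(R_ub)^\wedge_k$ has norm at most $C|k|\|b\|_{-n}$ from $H^n$ to $\mathbb C^3$. Its range has bounded dimension, so its Hilbert–Schmidt norm obeys the same bound. Squaring and summing against $|k|^{-6}$ gives (5.3).

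Write $T_u=D_u+E_u$, acting on general mean-zero fields. The matrix elements from frequency $j$ to $j+q$ are $-i\,j\cdot\hat u_q$ for $D_u$ and $i\,\hat u_q\otimes q$ for $E_u$, each multiplied by the cutoff. The cutoff is symmetric and $q\cdot\hat u_q=0$, so $D_u$ is skew-adjoint. Also $\|E_ub\|_{(m)}\le C|u|_1\|b\|_{(m)}$.

Up to the cutoff, $\mathcal C_\zeta$ therefore has matrix elements
$$\gamma_q(j)=-i(j\cdot\hat\zeta_q)\big(m(j+q)-m(j)\big)+i\,m(j+q)\,\hat\zeta_q\otimes q+i\,m(j)\,q\otimes\hat\zeta_q .$$
On the support of the cutoff, $|\gamma_q(j)|\le C|q||\hat\zeta_q|m(j)$. This proves (5.4), and it bounds the contribution of $E_u$ to (5.5).

The remaining term is $\langle\mathcal C_\zeta b,D_ub\rangle=\frac12\langle(\mathcal C_\zeta D_u-D_u\mathcal C_\zeta)b,b\rangle$. Up to cutoffs, the modes $\hat u_p$ and $\hat\zeta_q$ contribute to this commutator the matrix element
$$-i\,\gamma_q(j+p)\,(j\cdot\hat u_p)+i\,\big((j+q)\cdot\hat u_p\big)\gamma_q(j)$$
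from $j$ to $j+p+q$. Each term vanishes unless $|j+p+q|\asymp|j|$.

We claim that this element is at most $Cm(j)|p||\hat u_p||q|^2|\hat\zeta_q|$. If $|p|+|q|\ge|j|/4$, then $|j|\le8|p||q|$, and each term obeys the bound separately. Otherwise all cutoffs equal one, and the claim follows from
$$|\gamma_q(j+p)-\gamma_q(j)|\le C|p||q||\hat\zeta_q|\,m(j)/|j| .$$
Summing over $p$ and $q$ gives (5.5). ∎

For an Itô process $Y$, write $\operatorname{drift}Y$ for its drift and $\operatorname{var}Y$ for the trace of its quadratic variation rate. In the next lemma, $r$ is a reservoir that empties at the rate at which $Y$ receives noise. The conclusion is that $r$ and $Y$ are unlikely to become small together. For deterministic $r$, this is close to the estimates on controlled martingales in [2].

**Lemma 5.2.** *For each $K\ge1$ there are $\varepsilon_0,C>0$ with the following property. Let $Y\in\mathbb R^n$ and $r\ge0$ be Itô processes between bounded stopping times $t'\le t''$, with $r(t')>0$. Suppose that for some non-negative, adapted, time-integrable $X$ and $\Gamma$,*
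$$K^{-1}X\le\operatorname{var}Y\le KX,\qquad|\operatorname{drift}Y|\le KX^{1/2}+\Gamma r^{1/2},$$
$$-KX-\Gamma r\le\operatorname{drift}r\le-K^{-1}X+\Gamma r,\qquad\operatorname{var}r\le\varepsilon_0rX .$$
*Then there is a random variable $\mathfrak e\ge0$ with $\mathbb P(\mathfrak e>x\mid\mathcal F_{t'})\le e^{-x}$ such that, for all $t\in[t',t'']$,*
$$\log(|Y|^2+r)(t)\ge\log(|Y|^2+r)(t')-C\Big(1+\mathfrak e+\int_{t'}^t(1+\Gamma)\Big).$$

*Proof.* Let $\kappa=1/(12K^2)$ and $\lambda=K(K+3)/\kappa$. Set
$$\rho=\kappa|Y|^2,\qquad V=\rho+r,\qquad\Psi=\log V+\lambda\rho/V .$$
Then $\Psi_\rho=1/V+\lambda r/V^2$ and $\Psi_r=1/V-\lambda\rho/V^2$. All second derivatives are bounded by $3\lambda/V^2$. Moreover $\operatorname{var}\rho\le4\kappa K\rho X$.

In Itô's formula for $\Psi$, consider the term $\kappa\Psi_\rho\operatorname{var}Y$, the part of $\Psi_r\operatorname{drift}r$ proportional to $X$, and $\frac12\Psi_{\rho\rho}\operatorname{var}\rho$. Their sum is at least
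$$
\frac{\lambda\kappa\,rX}{KV^2}+\Big(\frac{\lambda\rho X}{KV^2}-\frac{KX}V\Big)-\frac{6\lambda\kappa K\rho X}{V^2}\ \ge\ \Big(\frac{\lambda\kappa}K-K\Big)\frac XV=\frac{3X}V .
$$
The other second-order terms are bounded by $C\varepsilon_0^{1/2}X/V$, which is at most $X/V$ for small $\varepsilon_0$. The remaining first-order terms are bounded by $C(X/V)^{1/2}+C\Gamma\le X/V+C(1+\Gamma)$. Thus
$$d\Psi\ge\big(X/V-C(1+\Gamma)\big)dt+d\mathcal N,\qquad d\langle\mathcal N\rangle\le C(X/V)\,dt,$$
for a local martingale $\mathcal N$ started at $t'$.

By the exponential martingale inequality, $\sup_t(-\mathcal N_t-\langle\mathcal N\rangle_t/C)$ has an exponential tail. Since $\Psi-\log(|Y|^2+r)$ is bounded, the estimate holds up to the first zero of $V$. It then shows that there is no such zero. ∎

### 5.2. Linear and quadratic forms

The velocity $v$ has size $\nu^{1/2}$, and it is too rough to be paired with a field controlled only in $H^{-s}$. We remove it by means of (2.2), in the spirit of the perturbed test function method [16].

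Let $\delta\in(0,1)$ be a small constant, fixed below. Define stopping times by $t_0=0$ and
$$t_{j+1}=\inf\{t>t_j:[\![z(t)-z(t_j)]\!]=\delta\}.$$
On $[t_j,t_{j+1})$ put $\zeta=z-z(t_j)$. Let $n_*$ be the number of $j\ge1$ with $t_j\le1$, and set
$$\Gamma_0=1+[\![\zeta]\!]\|v\|_\sigma+\|g\|_{s+1},\qquad\Gamma=\Gamma_0+\|S\|_{s+1}+\|w\|_{s+1}.$$

If $n_*\ge j$, the Hölder seminorm in Lemma 3.1 is at least $\delta j^\gamma$. Also $[\![\zeta]\!]\|v\|_\sigma\le\nu^{-1}\|v\|_\sigma^2+\|v\|_\sigma\mathbf 1_{n_*\ge1}$. Hence
$$\mathbb P(n_*\ge j)\le C_\delta\,\nu^{-2}j^{-4}\quad(j\ge1),\qquad\sup_t\mathbb E\,\Gamma_0(t)^2\le C_\delta .\tag{5.6}$$

By (5.2), $\|R_\zeta b\|\le C[\![\zeta]\!]\|b\|_{-s-2}$. For small $\delta$, the operator $J=(I-R_\zeta)^{-1}$ therefore exists on $H^n$ for $-s-2\le n\le0$, and
$$\|(J-I)b\|\le C[\![\zeta]\!]\,\|b\|_{-s-2}.\tag{5.7}$$
Define
$$\tilde b=Jb,\qquad X=\|\tilde b\|_{-s}^2,\qquad Z=\|\tilde b\|_{-s-1}^2 .$$
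The fields $b$ and $\tilde b$ have comparable norms in all these spaces, and also in $\|\cdot\|_*$.

The map $\zeta\mapsto R_\zeta$ is bounded from $H^\sigma$ to $\mathcal L(H^{-1})$. So $\tilde b$ is an Itô process in $H^{-1}$ between consecutive $t_j$. Apply the product rule to $b=\tilde b-R_\zeta\tilde b$ and use (2.2). The term $R_v\tilde b$ cancels, leaving
$$d\tilde b=(T_u\tilde b+\eta\Delta\tilde b+F)\,dt+\sum_iG_i\,dW^i,\qquad G_i=JR_{\xi_i}\tilde b,\tag{5.8}$$
$$F=(J-I)(T_u\tilde b+\eta\Delta\tilde b)+J\Big(R_y\tilde b-(L_u+\eta\Delta)R_\zeta\tilde b+\sum_iR_{\xi_i}G_i\Big).$$
We bound the first term of $F$ by (5.7) and (5.2). We bound $R_y\tilde b$ and $R_{\xi_i}G_i$ by (5.3), with $n=s+1$ and $n=3$ respectively. For the remaining term we use $\|L_uR_\zeta\tilde b\|_{-1}\le|u|_0\|R_\zeta\tilde b\|$. This gives
$$\sum_i\|G_i\|_{-3}^2\le CX,\qquad\|F\|_{-3}\le C\big(X^{1/2}+\Gamma Z^{1/2}\big).\tag{5.9}$$

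For a smooth vector field $\varphi$ and a weight $m$, define
$$Y^\varphi=\langle b+L_\zeta\tilde b,\varphi\rangle,\qquad\mathcal R_m=\langle(m+\mathcal C_\zeta)\tilde b,\tilde b\rangle .$$
By (5.4), $\mathcal R_m=(1+O(\delta))\|\tilde b\|_{(m)}^2$. Let $Y_{\mathcal V}=\sum_\varphi Y^\varphi\varphi$, the sum running over an orthonormal basis of $\mathcal V$.

**Lemma 5.3.** *For small constants $\delta$ and $h$, the following holds between consecutive $t_j$.*

*(1) If $\|\varphi\|_{s+3}\le1$, then $|Y^\varphi-\langle b,\varphi\rangle|\le C[\![\zeta]\!]Z^{1/2}$, $\operatorname{var}Y^\varphi\le CX$, and*
$$|\operatorname{drift}Y^\varphi-\langle L_yb,\varphi\rangle|\le CX^{1/2}+C[\![\zeta]\!]\big(\|v\|_\sigma+\|y\|_{s+1}\big)Z^{1/2}.$$
*Moreover, with $C$ depending on $\mathcal V$,*
$$|\operatorname{drift}Y_{\mathcal V}|\le C(X^{1/2}+\Gamma Z^{1/2}),\qquad\big|(\operatorname{var}Y_{\mathcal V})^{1/2}-q_{\mathcal V}(b)\big|\le C[\![\zeta]\!]X^{1/2}.$$

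*(2) Let $\ell=\ell(t)\in(0,2h]$ satisfy $\ell'=-1$. Let $r=\mathcal R_m$ for the weight*
$$m=\frac{\ell\,|k|^{-2s}}{1+\eta\ell|k|^2}.$$
*Then $\ell Z/C\le r\le C\ell X$ and*
$$-3X-C\Gamma r\le\operatorname{drift}r\le-\tfrac12X+C\Gamma r,\qquad\operatorname{var}r\le Ch\,rX .$$

*(3) For $m=|k|^{-2s}$, the form $\mathcal X=\mathcal R_m\asymp X$ satisfies $\operatorname{drift}\mathcal X\le C\Gamma\mathcal X$.*

*The constants $C$ do not depend on $\delta$ or $h$.*

*Proof.* (1) By (2.2), (5.1) and (5.8),
$$
dY^\varphi=\Big\langle L_yb+\eta\Delta b-L_vR_\zeta\tilde b+L_\zeta(T_u\tilde b+\eta\Delta\tilde b+F)+\sum_iL_{\xi_i}G_i,\ \varphi\Big\rangle dt+\sum_i\langle L_{\xi_i}\tilde b+L_\zeta G_i,\varphi\rangle\,dW^i .
$$
For $n>\frac32$, the algebra property of Sobolev spaces gives
$$|\langle L_ub,\varphi\rangle|=|\langle b,\operatorname{curl}\varphi\times u\rangle|\le C\|b\|_{-n}\|u\|_n\|\varphi\|_{n+1}.$$
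Use this with $n=s+1$ for $y$, with $n=\sigma$ for $v$, with $n=s+2$ for $\zeta$, and with $n=3$ for $\xi_i$ in the drift. In the martingale part, use $\sum_i\langle L_{\xi_i}\tilde b,\varphi\rangle^2\le C\|\tilde b\times\operatorname{curl}\varphi\|_{-s}^2\le CX$. Together with (5.2), (5.7) and (5.9), this proves (1).

(2) In Itô's formula we have $2\langle m\tilde b,T_u\tilde b\rangle=\langle\mathcal C_u\tilde b,\tilde b\rangle$. Its part containing $v$ cancels against the drift of $\zeta$. What remains is
$$
\begin{aligned}
\operatorname{drift}r={}&-\mathcal R_{\partial_\ell m}+2\eta\langle(m+\mathcal C_\zeta)\tilde b,\Delta\tilde b\rangle\\
&+\langle\mathcal C_y\tilde b,\tilde b\rangle+2\langle\mathcal C_\zeta\tilde b,T_u\tilde b\rangle\\
&+2\langle(m+\mathcal C_\zeta)\tilde b,F\rangle+\sum_i\big(\langle(m+\mathcal C_\zeta)G_i,G_i\rangle+2\langle\mathcal C_{\xi_i}\tilde b,G_i\rangle\big).
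\end{aligned}
$$
Both $m$ and $\partial_\ell m$ are weights, uniformly in $\eta$ and $\ell$. With $x=\eta\ell|k|^2$,
$$\partial_\ell m+2\eta|k|^2m=|k|^{-2s}\,\frac{1+2x+2x^2}{(1+x)^2}\in\big[\,|k|^{-2s},\,2|k|^{-2s}\big].$$
By (5.4), the first line therefore lies between $-(2+C\delta)X$ and $-(1-C\delta)X$. The second line is $O(\Gamma r)$ by (5.4) and (5.5). Since $\frac\ell2|k|^{-2s-2}\le m\le\ell|k|^{-2s}$, the third line is $O(\ell X+\Gamma r)$ by (5.9).

The martingale coefficients are $\langle\mathcal C_{\xi_i}\tilde b,\tilde b\rangle+2\langle(m+\mathcal C_\zeta)\tilde b,G_i\rangle$. Their squares sum to at most $C(r^2+r\ell X)\le C\ell rX$.

(3) The same formula holds without the term $\mathcal R_{\partial_\ell m}$. The resistive term is non-positive, and all other terms are $O(\Gamma X)$. ∎

We now fix $\delta$ so small that $\operatorname{var}Y_{\mathcal V_*}\asymp X$. This is possible by Lemma 4.1, and it determines a value of $K$. We then fix $h\le\frac14$ so small that $Ch\le\varepsilon_0(K)$. With these choices,
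$$\text{Lemma 5.2 applies to }(Y_{\mathcal V_*},r),\text{ with }C\Gamma\ell^{-1/2}\text{ in place of }\Gamma.\tag{5.10}$$

### 5.3. Lower bounds on the field

**Lemma 5.4.** *Almost surely $b(t)\neq0$ on $[0,1]$. For deterministic $0\le t'\le t''\le1$, there is $\mathfrak L\ge0$ with $\mathbb E\mathfrak L^2\le C$ such that*
$$\log\frac{\|b(t'')\|_*}{\|b(t')\|_*}\ge-C\int_{t'}^{t''}\big(\|S\|_{s+1}+\|w\|_{s+1}\big)dt-\mathfrak L .$$

*Proof.* By subdividing, we may assume $t''-t'\le h$. Take $\ell=t''+h-t\in[h,2h]$. Then $|Y_{\mathcal V_*}|^2+r\asymp\|b\|_*^2$.

Apply (5.10) successively on the non-empty intervals $[t_j,t_{j+1}]\cap[t',t'']$. This proves the inequality with
$$\mathfrak L=C\int_0^1\Gamma_0\,dt+C\sum_{j\ge0}\mathbf 1_{t_j\le t''}(1+\mathfrak e_j).$$
The event $\{t_j\le t''\}$ is known at the start of the $j$th interval. So the $j$th summand has $L^2$ norm at most $C\,\mathbb P(n_*\ge j)^{1/2}$, and (5.6) completes the proof. ∎

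Call a sequence of problems (5.1) *admissible* if $N$ is fixed, $\nu_n\to\infty$, $\tau_n\to0$, $\|b_n(0)\|_*=1$, and $\Theta_n\le\varepsilon_n$ for positive constants $\varepsilon_n\to0$. The resistivities $\eta_n\in(0,1]$ are arbitrary. We usually omit the index $n$.

Along an admissible sequence, $\mathbb P(n_*\ge1)\to0$ and $\sup_{[0,1]}[\![\zeta]\!]\to0$ in probability. Write $\overline{\mathbb P}(\cdot)$ for the supremum of $\limsup_n\mathbb P(\cdot)$ over all admissible sequences and all $N$. Recall that $S=0$ on $[0,\frac12]$.

**Lemma 5.5.**

*(1) $\overline{\mathbb P}(\sup_{[h,1/2]}X>M)\to0$ as $M\to\infty$. Along each admissible sequence, $\sup_{[h,1]}X$ is bounded in probability.*

*(2) $\overline{\mathbb P}\big(\|P_{\mathcal V_*}b(\frac12)\|\le e^{-x}\big)\le Cx^{-2}$ for $x\ge1$.*

*(3) $\overline{\mathbb P}\big(\|P_{\mathcal V_0}b(\frac12)\|\le\varrho\big)\to0$ as $\varrho\to0$.*

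*Proof.* (1) Lemma 5.3(2) with $\ell=2h-t$ gives
$$\mathbb E\int_0^{h\wedge t_1}e^{-C\int_0^t\Gamma}X\,dt\le2r(0)\le C .$$
By Lemma 5.3(3), the process $\mathbf 1_{t<t_1}e^{-C\int_0^t\Gamma}\mathcal X(t)$ is a non-negative supermartingale. Its expectation is non-increasing, so at $t=h$ it is at most $C/h$. The maximal inequality and (5.6) give both claims.

(2) Use Lemma 5.4 on $[0,\frac12-h]$. Then use (5.10) on $[\frac12-h,\frac12]$ with $\ell=\frac12+\varepsilon_n^2-t$. On this interval
$$\int\Gamma\ell^{-1/2}dt\le1+\int\Gamma_0\,\ell^{-1/2}dt,\tag{5.11}$$
which is bounded in $L^2(\Omega)$ by (5.6). On $\{n_*=0\}$ we thus have $\log(|Y_{\mathcal V_*}|^2+r)(\frac12)\ge-\mathfrak L'$, where $\mathbb E\mathfrak L'^2\le C$. By (1), both $r(\frac12)\le C\varepsilon_n^2X(\frac12)$ and $(Y_{\mathcal V_*}-P_{\mathcal V_*}b)(\frac12)$ tend to zero in probability. Chebyshev's inequality gives (2).

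(3) Call $\mathcal V$ *visible* if $\overline{\mathbb P}(\|P_{\mathcal V}b(\frac12)\|\le\varrho)\to0$ as $\varrho\to0$. By (2), $\mathcal V_*$ is visible. By Lemma 4.2(2), it suffices to show that a space $\mathcal V$ with a visible successor $\mathcal V'$ is itself visible.

Lemmas 4.2(1) and 5.3(1) give a constant $C'\ge1$ such that
$$\|P_{\mathcal V'}b\|\le C'\big(\|P_{\mathcal V}b\|+(\operatorname{var}Y_{\mathcal V})^{1/2}+[\![\zeta]\!]X^{1/2}\big).\tag{5.12}$$
Fix $\varepsilon>0$. We choose $M$, then $\varrho_1$, then $h'\le h$, so that the following conditions hold outside an event with $\overline{\mathbb P}\le\varepsilon$. Here $I=[\frac12-h',\frac12]$.

- $n_*=0$, and on $I$ we have $X\le M$ and $[\![\zeta]\!]M^{1/2}\le\varrho_1$.
- $\|P_{\mathcal V'}b(\frac12)\|\ge5C'\varrho_1$.
- On $I$, both $P_{\mathcal V}b$ and $P_{\mathcal V'}b$ stay within $\varrho_1$ of their values at time $\frac12$.

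The first condition uses (1), and the second uses the visibility of $\mathcal V'$. The third uses Lemma 5.3(1). Indeed, while $X\le M$, the processes $Y_{\mathcal V}$ and $Y_{\mathcal V'}$ have quadratic variation at most $CMh'$ on $I$. Their expected total drift is at most $CM^{1/2}(h'+\varepsilon_n)$.

Suppose that these conditions hold and that $\|P_{\mathcal V}b(\frac12)\|\le\varrho\le\varrho_1$. Then (5.12) gives $\operatorname{var}Y_{\mathcal V}\ge\varrho_1^2$ throughout $I$.

Apply Lemma 5.2 on $I$ to $Y_{\mathcal V}$ and the deterministic reservoir $r=\frac12+\varepsilon_n^2-t$. Stop at $t_1$, or as soon as $X>M$ or $\operatorname{var}Y_{\mathcal V}<\varrho_1^2$. The processes called $X$ and $\Gamma$ in that lemma are now $1$ and $CM^{1/2}\Gamma r^{-1/2}$. On the event under consideration no stopping occurs, so
$$\log\big(|Y_{\mathcal V}(\tfrac12)|^2+\varepsilon_n^2\big)\ge\log h'-\mathfrak L'' .$$
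By (5.11), $\mathbb E\mathfrak L''^2\le C_\varepsilon$. Hence $\limsup_{\varrho\to0}\overline{\mathbb P}(\|P_{\mathcal V}b(\frac12)\|\le\varrho)\le\varepsilon$, and $\mathcal V$ is visible. ∎

### 5.4. Proof of Theorem 5.1

*Step 1: the pulse.* For a smooth field $\varphi=(\varphi_1,\varphi_2,\varphi_3)$ and $0\le\lambda\le N$, put
$$\varphi^\lambda(x)=(\varphi-\lambda\cos x_2\,\varphi_1e_2)(x_1-\lambda\sin x_2,x_2,x_3).$$
Let $\psi_t=\varphi^{\lambda(t)}$ with $\lambda(t)=\int_{1/2}^ta$. We have $L_Sb=a\cos x_2\,b_2e_1-a\sin x_2\,\partial_1b$, and therefore
$$\langle L_Sb,\psi_t\rangle+\langle b,\partial_t\psi_t\rangle=0 .$$

Consider $Y^{\psi_t}$ on $[\frac12,\frac12+\tau]$, before time $t_1$. By Lemma 5.3(1) and this cancellation, its drift is bounded by
$$C_{N,\varphi}\,X^{1/2}\big(\Gamma_0+\|w\|_{s+1}+[\![\zeta]\!]\,a\big).$$
Its quadratic variation rate is at most $C_{N,\varphi}X$. Along an admissible sequence, the time integrals of both bounds tend to zero in probability, by (5.6) and Lemma 5.5(1). Thus
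$$\langle b(\tfrac12+\tau),\varphi^N\rangle-\langle b(\tfrac12),\varphi\rangle\to0\quad\text{in probability.}$$

We use this with two choices of $\varphi$. For a unit vector $\varphi\in\mathcal V_*$, we have $\|\varphi^N\|_{s+1}\le CN^{s+2}$. For $\varphi=(e_1+N\cos x_2\,e_2)\chi(x_3)$, we have $\varphi^N=e_1\chi(x_3)$. Up to errors that vanish in probability, it follows that
$$\|b(\tfrac12+\tau)\|_*\ge C^{-1}N^{-s-2}\|P_{\mathcal V_*}b(\tfrac12)\|,\tag{5.13}$$
$$\|b(\tfrac12+\tau)\|_*\ge C^{-1}N\|P_{\mathcal V_0}b(\tfrac12)\|-CX(\tfrac12)^{1/2}.\tag{5.14}$$

*Step 2: choice of $N$.* Let $K_0=\frac12\log N$ and $D=\log\|b(\frac12+\tau)\|_*$. For large $N$, (5.14) gives
$$\limsup_n\mathbb P(D<K_0)\le\omega(N):=\overline{\mathbb P}\big(\|P_{\mathcal V_0}b(\tfrac12)\|\le N^{-1/4}\big)+\overline{\mathbb P}\big(X(\tfrac12)>N\big).$$
By Lemma 5.5, $\omega(N)\to0$ as $N\to\infty$. By (5.13) and Lemma 5.5(2),
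$$\limsup_n\mathbb P\big(D<-(s+2)\log N-C-x\big)\le Cx^{-2}\qquad(x\ge1).$$

Lemma 5.4 bounds $\mathbb E(D^-)^2$ along the sequence. We may therefore apply the reverse Fatou lemma in the identity
$$\mathbb E\min\{D,K_0\}=K_0-\int_{-\infty}^{K_0}\mathbb P(D<x)\,dx .$$
By Lemma 5.4 again, the interval $[\frac12+\tau,1]$ costs at most $C$ in expectation. Hence
$$\liminf_n\mathbb Ed\ge\Big(\frac12-(s+3)\,\omega(N)\Big)\log N-C .$$
Fix $N$ so that the right side exceeds $4$.

There are then $\tau$, $\nu_1$ and $\varepsilon>0$ such that $\mathbb Ed\ge4$ whenever $\nu\ge\nu_1$ and $\Theta\le\varepsilon$ almost surely, for all $\eta$, $b(0)$ and $w$. Otherwise the choices $\tau=\varepsilon=1/n$ and $\nu_1=n$ would each have a counterexample. After normalising $b(0)$, these would form an admissible sequence violating the last display.

*Step 3: general $w$.* Constants may now depend on $N$ and $\varepsilon$. Lemma 5.4 gives
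$$K_0\ge d\ge-C-C\Theta-\mathfrak L,$$
which proves the bound on $\mathbb Ed^2$.

Switch $w$ off at the time when $\int_0^t\|w\|_{s+1}$ reaches $\varepsilon$, and let $d^\varepsilon$ be the resulting value of $d$. Then $\mathbb Ed^\varepsilon\ge4$, and $d=d^\varepsilon$ on $\{\Theta\le\varepsilon\}$. Consequently
$$\mathbb Ed\ge4-\mathbb E\big[\mathbf 1_{\Theta>\varepsilon}(C+C\Theta+\mathfrak L)\big]\ge4-C\,\mathbb E\Theta-C\,\mathbb P(\Theta>\varepsilon)^{1/2}\ge3-C_0\mathbb E\Theta .\qquad∎$$

## 6. Proof of Theorem 2.1

Fix $N$ and $\tau$ as in Theorem 5.1. We first show that the MHD velocity has the form (5.1), with $\Theta$ controlled by the magnetic energy. The almost sure statements then follow by the method of stochastic persistence [4, 11].

**(a) The feedback.** On $[0,1]$, the solution of (1.1) satisfies $u=v+S+g+w$, where
$$w(t)=e^{-\nu tA}u_0+\int_0^te^{-\nu(t-t')A}\big(B(b,b)-B(u,u)+B(v,v)\big)dt' .$$
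By (2.1), $\Theta\le C\bar\Theta$, where
$$\bar\Theta=\frac1\nu\Big(\|u_0\|_{-\sigma}+\int_0^1\big(\|b\|^2+\|u-v\|^2+\|v\|\|u-v\|\big)dt\Big).$$
Let $\vartheta(U_0)=\mathbb E\bar\Theta$. By Lemma 3.2, $\vartheta$ is continuous and grows at most quadratically.

For $b_0\neq0$, put $x_n=\log\|b(n)\|_*$ and $d_n=\min\{K_0,x_{n+1}-x_n\}$. By Theorem 5.1 and the Markov property, $b$ never vanishes, and
$$\mathbb E[d_n\mid\mathcal F_n]\ge3-C_1\vartheta(U_n),\qquad\mathbb E[d_n^2\mid\mathcal F_n]\le C_{\nu,\eta}(1+\|U_n\|^4).\tag{6.1}$$
The constant $C_1$ does not depend on $\nu$ or $\eta$.

Let $I_n=\mathbb E\int_0^n\|b\|^2dt$. We claim that there are $\nu_0$ and $C_2$ such that, for $\nu\ge\nu_0$, all $\eta\in(0,1]$ and all $U_0$,
$$C_1\sum_{k<n}\mathbb E\vartheta(U_k)\le n+\frac{C_2}\nu\big(1+\|U_0\|^2+I_n\big).\tag{6.2}$$
To prove this, put $y=u-v$. Lemma 3.3 gives
$$\nu^{1/2}\,\mathbb E\int_0^n\|y\|^2dt\le C\big(\|U_0\|^2+I_n+\nu^{1/2}n\big).\tag{6.3}$$

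On $[k,k+1]$, the Ornstein–Uhlenbeck process restarted from zero is $v^k(t)=v(t)-e^{-\nu(t-k)A}v(k)$. It satisfies
$$\mathbb E\int_k^{k+1}\|u-v^k\|^2dt\le2\,\mathbb E\int_k^{k+1}\|y\|^2dt+C,$$
$$\|v^k\|\|u-v^k\|\le\nu^{-1/2}\|v^k\|^2+\nu^{1/2}\|u-v^k\|^2 .$$
Since $S(k)=0$, Duhamel's formula and (2.1) also give
$$\|u(k)\|_{-\sigma}\le\|v(k)\|+e^{-\nu k}\|u_0\|+C\int_0^ke^{-\nu(k-t)}\big(\|v\|^2+\|y\|^2+\|b\|^2\big)dt .$$
Sum over $k$, and use Lemma 3.1 and (6.3). The result is
$$\nu\sum_{k<n}\mathbb E\vartheta(U_k)\le C\big(\nu^{1/2}n+1+\|U_0\|^2+I_n\big),$$
which implies (6.2) for large $\nu_0$.

**(b) Proof of (i).** Suppose that $I_n\le\nu n/C_2$. Then (6.1) and (6.2) give
$$\mathbb Ex_n\ge x_0+n-C(1+\|U_0\|^2).$$
Jensen's inequality and Lemma 3.3 give
$$\mathbb Ex_n\le\tfrac12\log\mathbb E\|b(n)\|^2\le\tfrac12\log\big(\|U_0\|^2+C\nu^{3/2}n\big).$$
Since $x_0\ge\log\|b_0\|_{-s-1}-1$, these two inequalities force
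$$n\le C\big(\log\nu+\|U_0\|^2+\log^+(1/\|b_0\|_{-s-1})\big).$$
For all larger $n$ we therefore have $I_n>\nu n/C_2$. Taking $n=\lfloor T\rfloor$ proves (i) with $c=1/(2C_2)$.

**(c) Bounds on invariant measures.** Let $\mu$ be invariant. It has all moments by Lemma 3.2(2). If $\mu$ is magnetised, then (i), stationarity and Fatou's lemma give
$$\mathbb E_\mu\int_0^1\|b\|^2dt\ge c\nu .\tag{6.4}$$
Integrate (6.3) against $\mu$, divide by $n$ and let $n\to\infty$. With Lemma 3.1 this yields
$$\mathbb E_\mu\int_0^1\|u\|^2dt\le C\nu+C\nu^{-1/2}\,\mathbb E_\mu\int_0^1\|b\|^2dt .$$
After decreasing $c$, this and (6.4) prove the inequality in (iii).

If instead $\mu$ is carried by $\{b=0\}$, the same limit in (6.2) gives
$$C_1\int\vartheta\,d\mu\le1 .\tag{6.5}$$

**(d) Empirical measures.** We repeatedly use the strong law of large numbers for martingale differences bounded in $L^2$. Lemma 3.2(2) supplies the required moments.

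Let $U_0$ be arbitrary. The strong law applied to $\|U_k\|^4$, together with Lemma 3.2(2), gives
$$\sup_n\int\|U\|^4d\mu_n<\infty\quad\text{a.s.}\tag{6.6}$$
The paths $v^k(k+\cdot)$ on $[0,1]$ are independent and identically distributed. So (6.6) and Lemma 3.2(1) show that $(\mu_n)$ is almost surely tight. The chain is Feller. Applying the strong law to a countable measure-determining family of bounded continuous functions shows that all limit points are invariant. For $b_0=0$, this produces an invariant measure carried by $\{b=0\}$.

Now let $b_0\ne0$. For an integer $L\ge1$, let $\Phi_L$ be a concave function whose derivative equals $1$ on $(-\infty,-2L]$, equals $0$ on $[-L,\infty)$, and is affine in between. Since $\Phi_L$ is non-decreasing,
$$\Phi_L(x_{k+1})-\Phi_L(x_k)\ \ge\ \Delta_k:=\Phi_L(x_k+d_k)-\Phi_L(x_k)\ \ge\ \Phi_L'(x_k)\,d_k-\frac{d_k^2}{2L}.$$
The function $\Phi_L$ is bounded above, so the sums $\sum_{k<n}\Delta_k$ are bounded above. Also $|\Delta_k|\le|d_k|$. The strong law, (6.1) and (6.6) give, almost surely,
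$$\limsup_n\int\Phi_L'(\log\|b\|_*)\,(3-C_1\vartheta)\,d\mu_n\le\frac{\mathfrak C}L,$$
where $\mathfrak C$ is random but independent of $L$.

Give $\Phi_L'(\log\|b\|_*)$ the value $1$ at $b=0$. The integrand is then continuous, with quadratic growth. By (6.6), the bound passes to every limit point $\mu$. Letting $L\to\infty$, we obtain
$$\int_{\{b=0\}}(3-C_1\vartheta)\,d\mu\le0 .$$
Both $\{b=0\}$ and its complement are invariant, so the restriction of $\mu$ to $\{b=0\}$ is invariant. By (6.5), the integral is at least $2\mu(b=0)$. Hence $\mu$ is magnetised. The ergodic decomposition now completes the proof of (iii).

The function $e(U)=\mathbb E_U\int_0^1\|b\|^2dt$ is non-negative and continuous. By the strong law,
$$\frac1n\int_0^n\|b\|^2dt-\int e\,d\mu_n\to0\quad\text{a.s.}$$
By (6.4) and the portmanteau theorem, $\liminf_n\int e\,d\mu_n\ge c\nu$. This completes the proof of (ii).

**(e) Proof of (iv).** Theorem 5.1 allows any initial field, so (6.1) also holds for the increments of $\log\|b'(n)\|_*$. All limit points of $(\mu_n)$ are now carried by $\{b=0\}$. By (6.5), (6.6) and the strong law,
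$$\liminf_n\frac1n\log\|b'(n)\|\ge2\quad\text{a.s.}$$
For $t\in[n,n+1]$, the energy estimate gives
$$\|b'(n+1)\|\le\|b'(t)\|\exp\Big(C\int_n^{n+1}\|u\|_\sigma\,dt'\Big).$$
By the decomposition in (a), these integrals are bounded in $L^2(\Omega)$. They are therefore almost surely $o(n)$, and (iv) follows. ∎
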